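\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\zz}{\mathbf{0}}
\newcommand{\add}{\mathrel{+}=}
\newcommand{\Ur}{\overrightarrow{U}}
\newcommand{\Ul}{\overleftarrow{U}}
\DeclareMathOperator{\pos}{pos}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\cells}{cells}
\DeclareMathOperator{\Sel}{Sel}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}{Definition}

\title{The Grigorchuk group is graph automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the first Grigorchuk group is (Cayley) graph automatic. Hence a graph automatic group can have intermediate growth, which answers a question of Miasnikov and Savchuk, and it can be an infinite torsion group. Neither is possible for an automatic group.
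\end{abstract}

\maketitle

\section{Introduction}

An automatic structure on a group, in the sense of \cite{WordProc}, is a regular set of words in the generators representing the group elements, together with finite state automata which recognize multiplication by each generator. Such a structure solves the word problem in quadratic time, but it is restrictive: an automatic group is finitely presented, is not an infinite torsion group, and has either polynomial or exponential growth.

Kharlampovich, Khoussainov and Miasnikov \cite{KKM} kept the automata and allowed the normal forms to be written in an arbitrary finite alphabet. The resulting {\em graph automatic}, or {\em Cayley automatic}, groups still have a quadratic time word problem, and much of the subsequent work asks how far this class extends. It contains the finitely generated nilpotent groups of class two and the lamplighter groups \cite{KKM}, all Baumslag-Solitar groups \cite{BK}, and, by a theorem of B\'erub\'e, Palnitkar and Taback \cite{BPT}, the higher rank lamplighter groups. Further examples are listed in \cite{BET}.

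These examples show that the finiteness properties of automatic groups are lost in the larger class. They leave open whether the restrictions on growth and torsion survive. Miasnikov and Savchuk ask in \cite[Question 1]{MS} whether there is a graph automatic group of intermediate growth, and the problem is also recorded by Elder and Taback in \cite{ET}. The closest earlier result we know is the main theorem of \cite{MS}, which exhibits an automatic Schreier graph of intermediate growth. We answer the question as follows.

\begin{theorem}\label{thm:main}
The first Grigorchuk group $G$ is graph automatic.
\end{theorem}

The group $G$ is an infinite $2$-group \cite{G80} of intermediate growth \cite{G84}. To our knowledge it is the first graph automatic group with either property. The familiar description of $G$ by a Mealy automaton concerns its action on a rooted tree, where every vertex has a finite orbit. Theorem \ref{thm:main} concerns the action of $G$ on itself. See \cite{Bar} for a framework containing both notions.

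The proof is by self-simulation. We use a subgroup $N$ of finite index in $G$ which contains $N^k$ with finite index for arbitrarily large $k$. Thus an element of $N$ consists of a finite amount of data and $k$ further elements of $N$, its {\em children}. Suppose that multiplication by each generator is carried out by a program, that is, a finite sequence of simple instructions, each recognized by an automaton. When $k$ is large, a generator moves each child only a small fraction of the way along an edge of the Cayley graph, so each child has to execute at most one instruction. We write the children side by side and execute all these instructions at once. We then arrange that the programs which do this are the programs we started with.

There are two main obstacles. First, a child takes more room inside its parent than on its own, and this loss threatens to compound from one generation to the next. We absorb it with padding, using the length reduction which underlies the subexponential growth of $G$. Second, no automaton can check that a nested encoding is well formed to all depths. We therefore arrange that every string is a normal form: a string which is not well formed is handed to one of the children as data.

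Self-simulation is a method from the theory of cellular automata and tilings, developed by G\'acs \cite{Gacs} and by Durand, Romashchenko and Shen \cite{DRS}. We also borrow three standard devices: Bennett's reversible erasure of intermediate results \cite{Ben}, the use of registers with unknown contents as in Ben-Or and Cleve \cite{BC}, and Barrington's use of commutators to compute conjunctions \cite{Barr}. The automata we obtain are enormous, and we do not estimate their size.

\section{The Grigorchuk Group}
\label{sec:G}

We recall what we need about $G$, and refer to \cite[Chapter VIII]{dlH} for details. All actions on words are right actions. An automorphism $g$ of the rooted tree $\{0,1\}^*$ has {\em sections} $g_v$, defined by $(vw)^g=v^gw^{g_v}$, and $(gh)_v=g_vh_{v^g}$. If $g$ fixes the first level we write $g=(g_0,g_1)$. The group $G$ is generated by the involution $a$ which changes the first letter of a word, and by
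$$b=(a,c),\qquad c=(a,d),\qquad d=(1,b).$$
Let $|g|$ denote word length in these generators, and let $E$ be the subgroup $\{1,b,c,d\}$. We use the following standard facts.
\begin{enumerate}
\item[(G1)] $G$ is an infinite $2$-group, every nontrivial normal subgroup has finite index, and both $\langle a\rangle$ and $E$ inject into $G/[G,G]$.
\item[(G2)] The normal closure $K$ of $[a,b]$ has index $16$, and $(g_0,g_1)\in K$ for all $g_0,g_1\in K$.
\item[(G3)] There is a constant $C_1$ so that $\sum_{v\in\{0,1\}^3}|g_v|\leq\frac34|g|+C_1$ for all $g\in G$.
\end{enumerate}
The inequality (G3) is usually stated for $g$ in the stabilizer of the third level. The general case follows on multiplying by one of finitely many coset representatives. Iterating it gives constants $C_j$ with
\begin{equation}\label{eqn:contract}
\sum_{v\in\{0,1\}^{3j}}|g_v|\leq (3/4)^j|g|+C_j .
\end{equation}

Let $N$ be the subgroup generated by the involutions in $K$. It is nontrivial and normal in $G$, so it has finite index, and is therefore generated by a finite set $S$ of involutions. Write $|g|_S$ for word length in $N$. Let $N_n$ be the group of tree automorphisms which fix level $n$ and whose sections at level $n$ all lie in $N$. By (G2) it is generated by involutions belonging to $K$. Hence $N_n\cong N^{2^n}$ is a subgroup of $N$. It is normal and of finite index, and a given nontrivial element lies in $N_n$ for only finitely many $n$.

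Let $\Gamma$ be the Cayley graph of $N$, with an edge of length one from $g$ to $gs$ for each $g\in N$ and $s\in S$. Thus $g$ and $gs$ are joined by two edges, and $N$ acts freely on $\Gamma$ from the left. The quotient $\RR$ is a rose with one oriented petal for each $s\in S$. Points of $\Gamma$ or $\RR$ at distance less than $1/2$ are joined by a unique geodesic. Call a point {\em rational} if its distance to the nearest vertex is rational.

The next lemma contains all the geometry we need. It rests on the fact that the Schreier graphs of $G$ on the levels of the tree are segments \cite{BG}; compare the description of limit spaces in \cite{Nek}.

\begin{lemma}[Contraction Lemma]\label{lemma:contraction}
There are a constant $C$, a function $\nu:\N\to\N$ with $\nu(r)/r\to0$, and for all $n\geq1$ and $v\in\{0,1\}^n$ a map $\pi_v$ from $N$ to the rational points of $\Gamma$, with the following properties.
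\begin{enumerate}
\item[(a)] $\pi_v(1)=1$, and $\pi_v(hg)=h_v\pi_v(g)$ for $h\in N_n$ and $g\in N$.
\item[(b)] For $g\in N$ and $s\in S$, the distance from $\pi_v(g)$ to $\pi_v(gs)$ is at most $C2^{-n}$.
\item[(c)] Fix an irrational point $\zeta\in\RR$ and $r\geq1$. If $n$ is sufficiently large, then for all $g,h\in N$ with $|h|_S\leq r$, there are at most $\nu(r)$ words $v\in\{0,1\}^n$ for which the geodesic from $\pi_v(g)$ to $\pi_v(gh)$ contains a lift of $\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $w=w_1\cdots w_n$, let $\varepsilon_i\in\{0,1\}$ be the parity of the number of zeros in $w_i\cdots w_n$, and set $\pos(w)=\sum_i2^{i-1}\varepsilon_i$. This is a bijection from level $n$ to $\{0,\dots,2^n-1\}$, with
$$\pos(1^n)=0,\qquad \pos(1^{n-1}0)=2^n-1,\qquad \lfloor \pos(uw)/2^{|u|}\rfloor=\pos(w).$$
Each of $a,b,c,d$ changes $\pos$ by at most one. Indeed $a$ changes only $\varepsilon_1$. An element of $E$ can change only the letter following the first zero. If that letter is $w_i$, then $\varepsilon_1=\cdots=\varepsilon_{i-1}\neq\varepsilon_i$, and exactly these $i$ digits change.

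Let $\kappa(r)$ be the supremum, over all $n$, all real $\xi$ and all $h\in G$ with $|h|\leq r$, of the number of $w\in\{0,1\}^n$ for which $\xi$ lies in the closed interval between $\pos(w)$ and $\pos(w^h)$. We claim that $\kappa(r)/r\to0$. Fix $j$. If $n\leq3j$ there are at most $8^j$ words. Otherwise write such a word as $w=uw'$ with $|u|=3j$. Then $\lfloor\xi/8^j\rfloor$ lies between the positions of $w'$ and $(w')^{h_u}$, so for each $u$ there are at most $2|h_u|+1$ choices of $w'$. By \eqref{eqn:contract} we have $\kappa(r)\leq2(3/4)^jr+2C_j+8^j$ for every $j$, which proves the claim.

Let $\XX$ be the graph whose vertices are the cosets $gE$ and $g\langle a\rangle$, with an edge $[g]$ of length one joining these two cosets for each $g\in G$. The {\em height} of a point of $[g]$ is its distance from $gE$. For $v\in\{0,1\}^n$ and $g\in G$, let $\hat\pi_v(g)$ be the point of the edge $[g_v]$ at height $\pos(v^g)/(2^n-1)$. Then $\hat\pi_v(hg)=h_v\hat\pi_v(g)$ for $h\in N_n$.

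Let $x\in\{a,b,c,d\}$ and $w=v^g$. If $x_w=1$, then $\hat\pi_v(g)$ and $\hat\pi_v(gx)$ lie on the same edge, at distance at most $1/(2^n-1)$. If $x_w\neq1$, then $x$ fixes $w$, and either $w=1^n$ and $x_w\in E$, or $w=1^{n-1}0$ and $x_w=a$. In these cases $\hat\pi_v(g)$ and $\hat\pi_v(gx)$ are the same vertex.

Since $N\leq[G,G]$, it acts freely on $\XX$ by (G1), with $[G:N]$ orbits of edges. The ends of $[1]$ lie in different orbits. So there is an $N$-equivariant map $\omega:\XX\to\Gamma$ which collapses $[1]$ to the vertex $1$ and sends each edge at constant speed to an edge path, possibly trivial. Let $D$ bound the lengths of these paths and the lengths $|s|$ for $s\in S$. Then $\pi_v=\omega\circ\hat\pi_v$ takes rational values and satisfies (a) and (b).

The points of $\XX$ which map to lifts of $\zeta$ have their heights in a set $H\subset(0,1)$ of at most $D[G:N]$ numbers. Take a geodesic in $\XX$ from $\hat\pi_v(g)$ to $\hat\pi_v(gh)$, where $|h|_S\leq r$. Its length is at most $Dr/(2^n-1)$. For large $n$ its image under $\omega$ lies in a subtree of $\Gamma$, and contains the geodesic from $\pi_v(g)$ to $\pi_v(gh)$. If the latter contains a lift of $\zeta$, then the geodesic in $\XX$ contains a point of height $\xi\in H$, and for large $n$ it lies within a single edge. Hence $\xi(2^n-1)$ lies between $\pos(v^g)$ and $\pos(v^{gh})$. This proves (c) with $\nu(r)=D[G:N]\kappa(Dr)$.
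\end{proof}

\section{Graph Automatic Groups}
\label{sec:automatic}

The {\em convolution} $\otimes(w,w')$ of two words is the word of pairs obtained by writing one above the other, and filling out the shorter one on the right with a new symbol $\diamond$. A relation between words is {\em regular} if the convolutions of its pairs form a regular language, and a partial function is regular if its graph is. Compositions of regular relations are regular.

\begin{defn}[\cite{KKM}]
A group $H$ with finite generating set $S$ is {\em graph automatic} if there is a bijection $g\mapsto w_g$ from $H$ to a regular language such that, for each $s\in S$, the {\em multiplier language} $\{\otimes(w_g,w_{gs})\mid g\in H\}$ is regular.
\end{defn}

This property does not depend on $S$. A group with a graph automatic normal subgroup of finite index is graph automatic \cite[Theorem 10.1]{KKM}, so it suffices to prove Theorem \ref{thm:main} for $N$.

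A {\em Mealy machine} is a deterministic finite automaton which writes one letter for each letter it reads. We use the following case of a theorem of Elgot and Mezei \cite{EM}.

\begin{lemma}[Sweep Lemma]\label{lemma:sweep}
A regular length preserving partial function is computed, on its domain, by a Mealy machine running from left to right followed by a Mealy machine running from right to left.
\end{lemma}

\begin{proof}
Fix an automaton for the graph of the function. At each position the first machine writes the input letter and the set of states which can be reached on the preceding input letters, with some choice of output letters. With this information the second machine traces an accepting run backwards and writes its output letters.
\end{proof}

\section{A regular language of normal forms}
\label{sec:nf}

Let $\BB$ be the set of infinite binary sequences with finitely many ones, and let $\zz$ be the zero sequence. For $x\in\BB$ let $|x|$ be the position of the last one, with $|\zz|=0$. Put
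$$Y=\BB\times\BB,\qquad o=(\zz,\zz).$$
Deleting trailing zeros and taking convolutions identifies $Y$ with a regular language. This will be our language of normal forms. We will construct a free and transitive action of $N$ on $Y$ by regular permutations, and the normal form of $g$ will be $o\cdot g$. In this section we describe the permutations from which the action is built.

Set $T=30$. Let $m\geq3$ be an integer, to be chosen at the very end, and call the elements of $\A=(\Z/2\Z)^m$ {\em symbols}. An integer $0\leq q<2^m$ is regarded as a symbol through its binary expansion, least significant bit first.

Cut a sequence $x\in\BB$ into {\em cells} of $1+Tm$ bits, and let $\cells(x)$ be the number of cells up to the last nonzero one. A cell consists of one bit followed by $T$ symbols, and is {\em active} if that bit is $1$. The active cell $10^{Tm}$ is called {\em blank}. We can write $x$ uniquely as
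$$x=\langle z,u\rangle:=z\,0\,u,$$
where $z$ is a finite, possibly empty, string of active cells and $u\in\BB$. We call $z=\reg(x)$ the {\em register} of $x$ and $u$ its {\em tail}. A register of $\ell$ cells consists of $T$ {\em tracks} $Z_1,\dots,Z_T\in\A^\ell$.

A {\em table} is a family $U=(M_q)_{q\in\A}$ of maps $M_q:\A^3\to\A^2$, called its {\em rows}. We view each row as a Mealy machine, which takes a state and two input symbols to a new state and an output symbol. For $J,X,X'\in\A^\ell$, define $W=\Ur(J,X,X')\in\A^\ell$ by
$$\sigma_0=0,\qquad (\sigma_p,W(p))=M_{J(p)}(\sigma_{p-1},X(p),X'(p))\quad(1\leq p\leq\ell).$$
Thus $J$ specifies which row is used at each position. Define $\Ul(J,X,X')$ in the same way, reading from right to left. We require every table to have the four rows
\begin{align*}
M_0(\sigma,\xi,\xi')&=(\sigma,0), & M_1(\sigma,\xi,\xi')&=(0,0),\\
M_2(\sigma,\xi,\xi')&=(0,\xi), & M_3(\sigma,\xi,\xi')&=(\xi,\sigma),
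\end{align*}
called {\em idle}, {\em reset}, {\em copy} and {\em delay} respectively.

Thompson's group $V$ acts on $\BB$ by prefix replacements. It is finitely generated and simple \cite{CFP}, so it has a finite generating set $S_V$ consisting of involutions. Fix $\rho\geq2$ so that each element of $S_V$ is given by replacing prefixes of length at most $\rho$ by words of length at most $\rho$.

Finally, the four {\em insertions} are the following injective maps from $\BB$ to $\BB$:
$$x\mapsto0x,\qquad x\mapsto10^{Tm}x,\qquad \langle z,u\rangle\mapsto\langle z,0u\rangle,\qquad \langle z,u\rangle\mapsto\langle z,1u\rangle.$$

\begin{defn}[instructions]
The {\em inner instructions} fix $(x,e)\in Y$ if $e$ begins with $1$. If $e$ begins with $0$, they alter one track of $\reg(x)$ by positionwise addition, as follows.
\begin{enumerate}
\item[(I1)] $Z_j\add q$, which adds a fixed integer $q$, regarded as a symbol, at every position.
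\item[(I2)] $Z_j\add\Ur(Z_{j_1},Z_{j_2},Z_{j_3})$ or $Z_j\add\Ul(Z_{j_1},Z_{j_2},Z_{j_3})$, where $j\notin\{j_1,j_2,j_3\}$.
\end{enumerate}
The {\em outer instructions} are the following. They fix all elements not mentioned.
\begin{enumerate}
\item[(O1)] Apply an element of $S_V$ to $e$.
\item[(O2)] For a fixed $j$, exchange $(x,00v)$ and $(x,01v)$ whenever track $j$ of $\reg(x)$ has no nonzero symbol.
\item[(O3)] For a fixed insertion $\psi$, exchange $(x,00v)$ and $(\psi(x),01v)$ for all $x,v\in\BB$.
\end{enumerate}
A {\em program} is a finite sequence of instructions.
\end{defn}

A program is a formal object which does not mention $m$ or the contents of $U$. It acts on $Y$, from the right, once we choose a table and an $m$ for which its constants are less than $2^m$.

\begin{lemma}\label{lemma:regular}
Every instruction acts as an involution or as the identity, and every program acts as a regular permutation of $Y$.
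\end{lemma}

\begin{proof}
The first statement is clear, since $\A$ has exponent two. An automaton locates the cells and the end of the register by counting modulo $1+Tm$. It can then check (I1) and (O2) directly, and (I2) by guessing the states $\sigma_p$. The instructions (O1) and (O3) displace the remainder of a sequence by a bounded number of places, which an automaton can also check.
\end{proof}

Define sizes by
$$\|x\|=(T+1)\cells(x),\qquad \|(x,e)\|=\|x\|+|e|,$$
and put $B=T+1+\rho$. We record three immediate properties of instructions.
\begin{itemize}
\item An inner instruction changes neither $\cells(x)$ nor $e$.
\item An outer instruction does not depend on $U$. It changes $\cells(x)$ by at most $1$ and $|e|$ by at most $\rho$, hence $\|(x,e)\|$ by at most $B$.
\item The effect of any instruction depends only on $x$ and the first $\rho$ bits of $e$. It replaces these bits by a word of length at most $2\rho$ and retains the rest of $e$.
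\end{itemize}

\section{Multiplier languages}
\label{sec:mult}

A {\em system with bound $\mu$} is a family of programs $(\theta_s)_{s\in S}$, each containing at most $\mu$ outer instructions. Given a system, we describe how the generators act on a parent whose children run these programs, and how the parent is encoded as a single element of $Y$. We then show that a system which reproduces itself in this way gives a graph automatic structure.

\subsection{The action on the children.}
On the petal $s$ of $\RR$ mark distinct irrational points, one for each instruction of $\theta_s$, in order. A path in $\RR$ with rational endpoints then acts on $Y$, by executing the instructions at the marks it crosses. By Lemma \ref{lemma:regular} this action depends only on the homotopy class of the path relative to its endpoints. The petal $s$ acts as $\theta_s$.

Choose $0<\eta<1/2$ smaller than the distance between any two marks, and smaller than the distance from any mark to the vertex. Choose an integer $R\geq\mu+2$ with
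\begin{equation}\label{eqn:R}
B\mu|S|\,\nu(R)\leq R.
\end{equation}
Then choose $n\geq2$ so large that
\begin{itemize}
\item $2RC2^{-n}<\eta$,
\item Lemma \ref{lemma:contraction}(c) holds for every mark, with $r=1$ and with $r=R$, and
\item $N_n$ contains no nontrivial element $g$ with $|g|_S\leq4$.
\end{itemize}
None of these choices involves $m$ or $U$. Put $F=N/N_n$ and $k=2^n$, write $|t|$ for the word length of $t\in F$ with respect to $S$, and number the words of level $n$ from $1$ to $k$.

For $t\in F$ let $p_i(t)\in\RR$ be the projection of $\pi_i(g)$, where $g$ is any element of the coset $t$. For a word $h=s_1\cdots s_r$ over $S$, let $p_i(t,h)$ be the path which joins $p_i(t),p_i(ts_1),\dots,p_i(th)$ by successive geodesics. Its length is at most $C2^{-n}|h|$, where from now on $|h|=r$ is the length of the word. Define a permutation $f_h$ of $F\times Y^k$ by
$$(t;y_1,\dots,y_k)f_h=\bigl(th;\ y_1\cdot p_1(t,h),\dots,y_k\cdot p_k(t,h)\bigr).$$
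Then $f_{hh'}=f_hf_{h'}$, and each $f_s$ is an involution without fixed points.

If $|h|\leq2R$, then $p_i(t,h)$ is shorter than $\eta$, so it is homotopic to a geodesic containing at most one mark. Thus {\em each child executes at most one instruction under $f_h$}. Lemma \ref{lemma:contraction} also gives the following.
\begin{enumerate}
\item[(P1)] If $r\in\{1,R\}$ and $|h|\leq r$, then at most $\mu|S|\nu(r)$ children execute an outer instruction.
\item[(P2)] If $|t|\leq R$ and $|h|\leq R$, then $p_i(t,h)$ stays within distance $\eta$ of the vertex, so no child executes any instruction.
\end{enumerate}

\subsection{Encoding the children.}
Write $y_i=(x_i,e_i)$. We treat $e_1$ and $e_2$ separately, and write an element of $F\times Y^k$ as $(\rr,e_1,e_2)$, where
$$\rr=(t;x_1,\dots,x_k,e_3,\dots,e_k)$$
is called its {\em record}. The sequences occurring in $\rr$ are its {\em fields}. For a word $h$ with $|h|\leq2R$, put
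$$\Lambda(\rr,h)=\sum_{i=3}^k\|y_i\cdot p_i(t,h)\|,$$
and write $\Lambda(\rr)$ when $h$ is empty. Many children may change size in one step, so we replace $\Lambda$ by the slowly varying upper bound
$$\Lambda^*(\rr)=\max_{|h|\leq R}\bigl(\Lambda(\rr,h)-|h|\bigr),$$
and define
$$\ell(\rr)=\|x_1\|+\|x_2\|+\Lambda^*(\rr)+\min(|t|,R).$$
These numbers do not depend on $U$, because each child executes at most one instruction and inner instructions preserve size. The point of the next lemma is that its last bound does not depend on the system.

\begin{lemma}[Padding Lemma]\label{lemma:padding}
We have $0\leq\Lambda^*(\rr)-\Lambda(\rr)\leq R$. If $(\rr,u,v)f_s=(\rr',u',v')$, then $|\ell(\rr')-\ell(\rr)|\leq2T+4$.
\end{lemma}

\begin{proof}
By (P1) and \eqref{eqn:R}, we have $\Lambda(\rr,h)\leq\Lambda(\rr)+R$ whenever $|h|\leq R$. This gives the first statement. It also shows that a word of length $R$ contributes no more to the maximum than the empty word, so the maximum is always attained with $|h|<R$. Choosing such an $h$ for $\rr'$, we get
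$$\Lambda^*(\rr')=\Lambda(\rr,sh)-|h|\leq\Lambda^*(\rr)+1.$$
By symmetry $\Lambda^*$ changes by at most $1$. So does $\min(|t|,R)$, while each of $\|x_1\|$ and $\|x_2\|$ changes by at most $T+1$.
\end{proof}

The {\em code} $\overline{\rr}$ is the following register of $\ell(\rr)$ cells.
\begin{itemize}
\item Track $1$ consists of zeros, called {\em padding}, followed by the fields in order. For a field $x_i$ we write its first $\cells(x_i)$ cells, each in $T+1$ consecutive positions called {\em slots}: slot $0$ holds the first bit of the cell, and slots $1,\dots,T$ hold its symbols. For a field $e_i$ we write its first $|e_i|$ bits, one in each position.
\item Track $2$ holds at each position a {\em label}, which states $t$, the field to which the position belongs (or that it is padding), and the slot if there is one. The finitely many labels are numbered by positive integers, and $m$ is taken large enough that these are symbols.
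\item Tracks $3,\dots,T$ are zero.
\end{itemize}
By Lemma \ref{lemma:padding} the padding has length between $0$ and $2R$.

Let $\rr_t$ be the record with first entry $t$ and all fields $\zz$. By (P2),
\begin{equation}\label{eqn:quiet}
\ell(\rr_t)=|t|\quad\text{and}\quad(\rr_t,u,v)f_s=(\rr_{ts},u,v)\qquad\text{if }|t|\leq R.
\end{equation}
The record $\rr_1$ is the only one with the empty code, and a nonempty code clearly determines its record. Fix $s_0\in S$, put $\rr_*=\rr_{s_0}$, and let $\CC$ be the set of codes of all records other than $\rr_*$. Define $\gamma:F\times Y^k\to Y$ by
$$\gamma(\rr,u,v)=\begin{cases}
(\langle\overline{\rr},u\rangle,\,0v)&\text{if }\rr\neq\rr_*,\\
(u,\,1v)&\text{if }\rr=\rr_*\text{ and }\reg(u)\in\CC,\\
(u,\,v)&\text{if }\rr=\rr_*\text{ and }\reg(u)\notin\CC.
\end{cases}$$
The three cases produce, once each, the pairs $(x,e)$ with $\reg(x)\in\CC$ and $e$ beginning with $0$, those with $\reg(x)\in\CC$ and $e$ beginning with $1$, and those with $\reg(x)\notin\CC$. So $\gamma$ is a bijection. Note that $\gamma(1;o,\dots,o)=o$.

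\subsection{A system which reproduces itself.}
The following theorem is proved in Sections \ref{sec:aut1} and \ref{sec:aut2}.

\begin{theorem}\label{thm:fixed}
There are a system $(\theta_s)_{s\in S}$, an integer $m$ and a table $U$ such that
$$\gamma(\xi f_s)=\gamma(\xi)\cdot\theta_s\qquad\text{for all }\xi\in F\times Y^k\text{ and }s\in S.$$
\end{theorem}

\begin{prop}\label{prop:action}
For a system as in Theorem \ref{thm:fixed}, the assignment $s\mapsto\theta_s$ defines a free and transitive action of $N$ on $Y$.
\end{prop}

\begin{proof}
For a word $h$ over $S$ let $\theta_h$ be the corresponding product of the permutations $\theta_s$. It is conjugate by $\gamma$ to $f_h$. In particular each $\theta_s$ is an involution.

{\em The relations hold.} We show by induction on $|h|$ that $\theta_h=1$ if $h$ is trivial in $N$. Suppose $h$ is such a word and is not empty. Then $th=t$, and each $p_i(t,h)$ lifts to a closed path in $\Gamma$ of length at most $C2^{-n}|h|<|h|$. This path is freely homotopic to a closed edge path, possibly trivial, which is no longer. Ignoring the directions of its edges, the edge path spells a shorter word which is trivial in $N$, so it acts trivially on $Y$. The action of $p_i(t,h)$ is conjugate to this one and is therefore trivial. Thus $f_h=1$, and $\theta_h=1$.

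So $N$ acts on $Y$. If a word $h$ represents an element $g\in N_n$, then by Lemma \ref{lemma:contraction}(a) the path $p_i(1,h)$ lifts to a path from $1$ to $g_i$. Hence
\begin{equation}\label{eqn:product}
\gamma(1;y_1,\dots,y_k)\cdot g=\gamma(1;y_1\cdot g_1,\dots,y_k\cdot g_k)\qquad(g\in N_n).
\end{equation}

{\em The stabilizer of $o$ is trivial.} If $g$ fixes $o=\gamma(1;o,\dots,o)$, then $g\in N_n$, and by \eqref{eqn:product} each $g_i$ fixes $o$. By induction $g$ fixes level $jn$ of the tree for every $j$, so $g=1$.

{\em The action is transitive.} We show that $y=(x,e)$ lies in $o\cdot N$ by induction on the pair $(\cells(x),|e|)$, ordered lexicographically. Let $y\neq o$, and write $y=\gamma(t;y_1,\dots,y_k)$, with record $\rr$. Let $y_i'=(x_i',e_i')$ be the image of $y_i$ under a shortest path from $p_i(t)$ to the vertex of $\RR$. Acting by a word which takes $t$ to $1$, we see that the orbit of $y$ contains an element $\gamma(1;y_1'',\dots,y_k'')$ with $y_i''\in y_i'\cdot N$. By \eqref{eqn:product}, and since $N_n$ is the full product $N^k$, it is enough to show that each $y_i'$ lies in $o\cdot N$. We check that $y_i'$ precedes $y$. Recall from (P2) that $y_i'=y_i$ if $|t|\leq R$.

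If $x=\zz$, then $\reg(x)$ is empty and so lies in $\CC$. Then $y$ is $\gamma(\rr_1,\zz,v)$ or $\gamma(\rr_*,\zz,v)$, where $v$ is $e$ with its first bit removed. So $y_2'=(\zz,v)$ with $|v|<|e|$, and the other $y_i'$ equal $o$.

If $x\neq\zz$ and $\rr\in\{\rr_1,\rr_*\}$, then every $x_i'$ is $\zz$. In the remaining case
$$\cells(x)\geq\ell(\rr)\geq\max\{1,\ (T+1)\cells(x_i)+\min(|t|,R)\}.$$
If $|t|\leq R$, this gives $\cells(x_i')=\cells(x_i)<\cells(x)$. If $|t|>R$, the path to the vertex crosses at most $\mu$ outer instructions, so $\cells(x_i')\leq\cells(x_i)+\mu<\cells(x)$.
\end{proof}

Granting Theorem \ref{thm:fixed}, the map $g\mapsto o\cdot g$ is a bijection from $N$ to $Y$, and the multiplier language of $s$ is the graph of $\theta_s$. This is regular by Lemma \ref{lemma:regular}, so Theorem \ref{thm:main} follows.

\section{Construction of automata I}
\label{sec:aut1}

In this section we build three kinds of programs. Each is written down without reference to $m$ or $U$, and has the stated effect for every table and every $m$ large enough for its constants.

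\subsection{Evaluating terms.}
A {\em term} is an expression built from variables and nonnegative integer constants using sums, shifts by one place to the left or right, and the ternary operations $\Ur$ and $\Ul$. Terms are evaluated in $\A^\ell$. A constant denotes a constant word, and a shift fills the vacated position with $0$. The {\em depth} of a term is the greatest number of nested operations $\Ur$ and $\Ul$ in it. Sums and shifts do not count towards the depth.

\begin{lemma}[Evaluation Lemma]\label{lemma:eval}
Let $\tau$ be a term of depth at most $r$ whose variables are tracks other than $Z_j$, and reserve $4r+3$ further tracks. There is a sequence of inner instructions which performs $Z_j\add\tau$, and changes nothing else, on every register whose reserved tracks are zero.
\end{lemma}

\begin{proof}
First let $\Theta$ be a composition of shifts, and let $Z,Z',Z''$ be three distinct tracks. We claim that $Z\add\Theta Z'$ can be performed using $Z''$, whatever it contains, and one zero track. If $\Theta$ is the identity or a single shift, write the number of the copy or delay row on the zero track, apply (I2), and erase the number again. If $\Theta=\Theta_1\Theta_2$, perform by induction
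$$Z\add\Theta_1Z'',\qquad Z''\add\Theta_2Z',\qquad Z\add\Theta_1Z'',\qquad Z''\add\Theta_2Z',$$
each step using the remaining one of the three tracks. Since shifts are additive, this proves the claim.

Now $\tau$ is a sum of compositions of shifts applied to variables, to constants, and to terms $\Ur(\tau_1,\tau_2,\tau_3)$ or $\Ul(\tau_1,\tau_2,\tau_3)$ with the $\tau_i$ of depth at most $r-1$. We add the summands to $Z_j$ one at a time. Those of the first two kinds need at most three reserved tracks. For the third kind, compute $\tau_1,\tau_2,\tau_3$ in turn on three reserved tracks, and the value of $\Ur$ or $\Ul$ on a fourth. Add the required shift of this value to $Z_j$, and undo the computation. The other $4(r-1)+3$ reserved tracks suffice for each of these steps.
\end{proof}

As $T=30$, we can evaluate terms of depth $5$, however long, while keeping data on tracks $1$ to $4$.

\subsection{Tests and exchanges.}
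An {\em atomic test} is a condition on registers of the form ``after the sequence $W$ of inner instructions, track $j$ is zero''. A {\em test} is a Boolean combination of atomic tests, and its {\em shape} is the Boolean formula used. We identify a test with the set of registers which satisfy it. For a test $P$ and $\phi\in V$, let $\phi^P$ be the permutation of $Y$ which applies $\phi$ to $e$ if $\reg(x)\in P$, and otherwise does nothing.

\begin{lemma}\label{lemma:test}
There is a program for $\phi^P$ whose number of outer instructions depends only on $\phi$ and the shape of $P$.
\end{lemma}

\begin{proof}
Let $\phi_0\in V$ exchange the prefixes $00$ and $01$. If $P$ is atomic, then $\phi_0^P$ is $W$, followed by (O2), followed by $W$ in reverse. Conjugating with instructions (O1) gives $\phi^P$ for every conjugate $\phi$ of $\phi_0$, and these conjugates generate the simple group $V$. For negations we use $\phi^{\neg P}=\phi\,(\phi^P)^{-1}$. For conjunctions we use $[\phi_1^P,\phi_2^{Q}]=[\phi_1,\phi_2]^{P\wedge Q}$, and the fact that every element of $V$ is a product of commutators.
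\end{proof}

A {\em routine} is a finite sequence of inner instructions and insertions. We regard it as an injective map $\BB\to\BB$, the inner instructions acting as they do when $e$ begins with $0$. The next lemma lets us prescribe a permutation on well formed inputs without disturbing any others.

\begin{lemma}[Exchange Lemma]\label{lemma:exchange}
Let $P$ be a test, $\psi_0,\psi_1$ routines, and $\beta_0,\beta_1$ binary words. There is a program with the following property. Whenever the two sets
$$Y_j=\{(\psi_j(x),\beta_jv)\mid \reg(x)\in P,\ v\in\BB\},\qquad j=0,1,$$
are disjoint, it exchanges $(\psi_0(x),\beta_0v)$ with $(\psi_1(x),\beta_1v)$ for all such $x$ and $v$, and fixes the rest of $Y$. Its number of outer instructions depends only on the shape of $P$, the words $\beta_j$, and the number of insertions in the routines.
\end{lemma}

\begin{proof}
By treating separately the four possibilities for the first two bits of $v$, we may assume that $\beta_0$ and $\beta_1$ have length at least two. Choose a word $\beta$ of length two which is a prefix of neither. Then $Y_2=\{(x,\beta v)\mid\reg(x)\in P,\ v\in\BB\}$ is disjoint from $Y_0$ and $Y_1$.

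In $\psi_j$, replace each insertion by the corresponding instruction (O3), followed by a program exchanging the prefixes $00$ and $01$ of $e$. The resulting program sends $(x,00v)$ to $(\psi_j(x),00v)$ and fixes $(x,10v)$. Follow it by an element of $V$ which sends $00v$ to $\beta_jv$ and $10v$ to $\beta v$ for all $v$. Such an element exists because each pair of prefixes defines two disjoint cylinders with nonempty complement. Call the whole program $g_j$.

Let $\phi\in V$ exchange the prefixes $00$ and $10$. Then $h_j=g_j^{-1}\phi^Pg_j$ exchanges corresponding elements of $Y_j$ and $Y_2$ and fixes everything else. The required program is $h_0h_1h_0$.
\end{proof}

\section{Construction of automata II}
\label{sec:aut2}

We now prove Theorem \ref{thm:fixed}. To avoid circularity, everything that depends on the system is placed in the table rather than in the programs. Our terms will contain subterms $\Ur(q,\cdot,\cdot)$ and $\Ul(q,\cdot,\cdot)$ in which the constant $q\geq4$ names a {\em free row}, to be filled in later. Each use of one of the constructions below takes new free rows.

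\subsection{Information which does not depend on $m$.}
Fix a system and the choices made in Section \ref{sec:mult}. The {\em shadow} of a symbol consists of its first bit, its last bit, and whether its other bits are all zero. The {\em outline} of a register is the word which gives, at each position, the shadow of the symbol on track $1$ together with the symbol on track $2$. Here all symbols on track $2$ other than $0$ and the labels are replaced by a single error letter. Outlines are words over a finite alphabet which does not depend on $m$.

A set of registers is {\em visible} if it consists of the registers whose tracks $3,\dots,T$ are zero and whose outline lies in some regular language independent of $m$ and $U$. A function on registers is {\em visible} if it is obtained by applying to the outline a regular length preserving partial function independent of $m$ and $U$.

When $m$ is large, the states and letters of the two machines given by Lemma \ref{lemma:sweep} can be numbered by symbols, with initial states $0$. So any visible function is computed from the first two tracks $X,L$ by the term
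\begin{equation}\label{eqn:Pi}
\Pi=\Ul\bigl(q',\Ur(q,X,L),0\bigr),
\end{equation}
once the free rows $q$ and $q'$ are suitably filled. This term has depth two, and is the same for all visible functions.

Fix $s\in S$ and $\alpha,\beta\in\{0,1\}^\rho$. For each record $\rr$ there are a record $\rr'$ and unique words $\alpha',\beta'$ of length at most $2\rho$ with
\begin{equation}\label{eqn:step}
(\rr,\alpha u,\beta v)f_s=(\rr',\alpha'u,\beta'v)\qquad\text{for all }u,v\in\BB.
\end{equation}
Define the {\em summary} of $\rr$ to consist of the following data:
\begin{itemize}
\item the element $t$, and the first $\rho$ bits of each $e_i$, these being $\alpha$ and $\beta$ for $i=1,2$;
\item for each child $i$ and each outer instruction, which insertion or inverse of an insertion, if any, the instruction applies to $x_i$, which word it substitutes for the first $\rho$ bits of $e_i$, and by how much it changes the written length of each field of that child.
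\end{itemize}
Summaries range over a finite set which does not depend on $m$.

\begin{lemma}\label{lemma:summary}
The summary of $\rr$ is computed from the outline of $\overline{\rr}$ by a finite automaton independent of $m$ and $U$. It determines $\alpha'$, $\beta'$, $\ell(\rr')-\ell(\rr)$ and the lengths of the padding in $\overline{\rr}$ and $\overline{\rr'}$. The set $\CC$ is visible.
\end{lemma}

\begin{proof}
The labels give $t$ and identify the fields and slots, and the shadows give the bits of the fields $e_i$. In a field $x_i$, the bits in slot $0$ show where the register ends. The shadows then show which of its tracks vanish and whether its first cell is blank. They also give the first bit of the tail, which is the first bit in slot $1$ of the first inactive cell, or $0$ if that cell is not written. This decides what each outer instruction does.

Inserting or deleting a blank cell changes $\cells(x_i)$ by one. Now suppose that a single bit is inserted or deleted, and that the part of $x_i$ after that bit is nonzero. Then an insertion creates a cell exactly when the last written bit is $1$, and a deletion removes a cell exactly when the last written cell is $10^{Tm}$. If the part after that bit is zero, a cell is created or removed exactly when the bit is $1$. All these conditions can be read from the shadows. The change in $|e_i|$ is determined by the first $\rho$ bits of $e_i$ and by whether $|e_i|>\rho$. This proves the first statement.

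For $|h|\leq2R$, each child executes under $f_h$ at most one instruction, which is determined by $t$ and $h$. Inner instructions do not change sizes. So the summary determines $\Lambda(\rr,h)-\Lambda(\rr)$ for all such $h$. Since $\Lambda(\rr',h)=\Lambda(\rr,sh)$ for $|h|\leq R$, the second statement follows.

Finally, a nonempty register with tracks $3,\dots,T$ zero is a code if and only if the following hold: the labels occur in a correct sequence, the padding is zero, the positions meant for bits hold $0$ or $1$, no field ends in a superfluous zero cell or zero bit, and the padding has the length dictated by the summary. These are regular conditions on the outline, as is the condition of being different from $\overline{\rr_*}$.
\end{proof}

\subsection{Simulating one step.}

\begin{lemma}[Simulation Lemma]\label{lemma:sim}
For each $\mu$ there is a pair $\tau=(\tau_1,\tau_2)$ of terms of depth at most $5$, in two variables, with the following property. Let a system with bound $\mu$ be given, along with $s$, $\alpha$ and $\beta$, and let $m$ be sufficiently large. Then the free rows of $\tau$ can be filled so that, whatever the remaining rows of $U$, the following holds for all $\rr,\rr'$ as in \eqref{eqn:step}. If the shorter of $\overline{\rr}$ and $\overline{\rr'}$ is extended on the left by blank cells to the length of the longer, then $\tau$ carries the first two tracks of $\overline{\rr}$ to the first two tracks of $\overline{\rr'}$.
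\end{lemma}

\begin{proof}
Put $\Delta=B\mu|S|\nu(1)+T+1$, and call the variables $X$ and $L$. A {\em plan} is a visible function which assigns to each position $p$ one of the following orders, referring to some word $W\in\A^\ell$.
\begin{itemize}
\item Write a specified constant. This may be $0$, $1$, a label, or a constant occurring in the system.
\item For a specified $\delta$ with $|\delta|\leq\Delta$, write the symbol $W(p+\delta)$, either unchanged or with its bits moved one place in a specified direction and a specified bit put in the vacated place.
\end{itemize}
For a term $W$ let $W^{\delta}$ be its shift with $W^\delta(p)=W(p+\delta)$, and put
$$\Sel(W)=\sum_{|\delta|\leq\Delta}\Ur(q_\delta,\Pi,W^\delta),$$
where $\Pi$ is the term \eqref{eqn:Pi} and the $q_\delta$ are free rows. This term can carry out any plan: let $\Pi$ compute the plan, let row $q_\delta$ carry out the orders with offset $\delta$ and write $0$ otherwise, and count the constants as orders with offset $0$. Now define
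$$X_1=X+\Sel(X)+\Ur\bigl(\Sel(X),\Sel(X),\Sel(X)\bigr)+\Ul\bigl(\Sel(X),\Sel(X),\Sel(X)\bigr),$$
$$\tau_1=\Sel(X_1),\qquad \tau_2=\Sel(X),$$
where each of the nine displayed occurrences of $\Sel$ has its own plan. The terms $\Sel(X)$, $X_1$ and $\tau_1$ have depths $3$, $4$ and $5$, and they depend only on $\mu$. It remains to choose the plans.

{\em Inner instructions.} The summary tells us which children execute an inner instruction with $e_i$ beginning with $0$, and what these instructions are. We arrange that $X_1$ is $X$ with all of them carried out. For each such child executing $Z_j\add q$, the first plan writes $q$ in slot $j$ of every cell of $\reg(x_i)$. It writes $0$ elsewhere.

The next three plans produce the arguments of $\Ur$. For each such child executing $Z_j\add\Ur(Z_{j_1},Z_{j_2},Z_{j_3})$, they write in slot $j$ of every cell of $\reg(x_i)$ the symbols from slots $j_1$, $j_2$ and $j_3$ of that cell, respectively. At the first position of each nonempty field $x_1,\dots,x_k$, the first of these plans writes $1$, the number of the reset row. Everywhere else all three write $0$, so that the idle row is used. The sweep therefore reaches the first slot $j$ of each such child in state $0$, and passes through the same states as the child's own sweep, because it uses the same table. It writes the required increments in slot $j$, and $0$ elsewhere.

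The arguments of $\Ul$ are chosen in the same way. This sweep enters each field from the right in state $0$, since it has used only the idle row since it started or was last reset. All seven plans are visible, by Lemma \ref{lemma:summary} and because the end of each $\reg(x_i)$ can be seen in the outline.

{\em Outer instructions.} A child which executes an outer instruction executes no inner one, so its fields are the same in $X_1$ as in $X$. By (P1) there are at most $\mu|S|\nu(1)$ such children. The old and new codes are aligned at their right ends, so each boundary between fields moves by at most $B\mu|S|\nu(1)$ places. These displacements, the new element $ts$ and the length of the new padding are determined by the summary. Hence the new track of labels is a visible function, and we let $\tau_2$ write it.

Consider a position of the new first track. If it lies to the left of the fields, it holds $0$. If it lies in a field $e_i$, or in slot $0$ of a field $x_i$, it holds a bit which is known from the summary or from a shadow at bounded distance. If it lies in a newly created cell, it holds $0$ or $1$, known in the same way. In all other cases it holds the symbol from the same slot of the same or an adjacent cell of the old field in $X_1$, with cells counted from the start of the field. If a single bit has been inserted or deleted at or before the start of that symbol, its bits are moved one place. The incoming bit is then the inserted bit, or $0$, or the first or last bit of a neighboring entry. No other case arises, because bits are inserted and deleted only at the start of $x_i$ or at the start of a symbol.

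So the new first track is obtained from $X_1$ by orders of the permitted kinds, with offsets at most $\Delta$. The order at $p$ is determined by the summary, the part of the outline within a distance of $p$ which is bounded independently of $m$, and the location of that part relative to the ends of the registers $\reg(x_i)$. It is therefore a visible function, and we take it as the plan of $\tau_1$.

None of the nine plans depends on $U$, so neither do the contents of the free rows.
\end{proof}

\subsection{Assembling the programs.}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $\mu$ be arbitrary for the moment. For each $s\in S$ we write down a program $\theta_s^\mu$, depending only on $\mu$ and $s$, with the following property.
\begin{enumerate}
\item[($*$)] For every system with bound $\mu$ and all sufficiently large $m$, the free rows can be filled so that $\gamma(\xi f_s)=\gamma(\xi)\cdot\theta_s^\mu$ for all $\xi$ and $s$. Here $\gamma$ and $f_s$ are those of the given system, and both sides use the same table.
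\end{enumerate}
The involution $f_s$ is a product of disjoint transpositions. We divide these into finitely many families and apply Lemma \ref{lemma:exchange} to each.

{\em Transpositions not involving $\rr_*$.} Order $F$ arbitrarily. The two members of a transposition have different entries $t\in F$, so we may write it as
$$(\rr,\alpha u,\beta v)\longleftrightarrow(\rr',\alpha'u,\beta'v),$$
with notation as in \eqref{eqn:step}, where the left side has the lexicographically smaller value of $(\ell(\rr),t)$. Its {\em type} is $(\alpha,\beta,\alpha',\beta',\delta)$, where $\delta=\ell(\rr')-\ell(\rr)$. By Lemma \ref{lemma:padding} we have $0\leq\delta\leq2T+4$. So the types lie in a finite set which depends only on $\rho$ and $T$. We write one program for each element of this set.

Fix a type, and let $P$ be the set, possibly empty, of codes $\overline{\rr}$ of the records which occur on the left of a transposition of this type. By \eqref{eqn:quiet}, the condition $\rr'\neq\rr_*$ is equivalent to $\rr\neq\rr_{s_0s}$. So $P$ is visible by Lemma \ref{lemma:summary}. Let $\Pi$ compute the visible function which writes $0$ everywhere on the outlines of members of $P$, and $1$ everywhere on other outlines. A nonempty register lies in $P$ if and only if it passes the test
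\begin{center}
tracks $3,\dots,T$ are zero, and track $3$ is zero after $Z_3\add\Pi(Z_1,Z_2)$,
\end{center}
where the last operation is performed as in Lemma \ref{lemma:eval}. The empty register always passes this test. By \eqref{eqn:quiet} it lies in $P$ exactly when $s\neq s_0$, $\alpha'=\alpha$, $\beta'=\beta$ and $\delta=1$. For the other types we exclude it by also requiring that track $3$ not be zero after $Z_3\add1$. Thus $P$ is given by a test which is written without reference to the system.

Let $\psi_0$ be the routine which inserts $\alpha$ at the start of the tail. Let $\psi_1$ insert $\alpha'$ at the start of the tail, insert $\delta$ blank cells, and then perform
\begin{gather*}
(Z_3,Z_4)\add\tau(Z_1,Z_2),\qquad (Z_1,Z_2)\add\tau'(Z_3,Z_4),\\
(Z_1,Z_2)\add(Z_3,Z_4),\qquad (Z_3,Z_4)\add(Z_1,Z_2),
\end{gather*}
using Lemma \ref{lemma:eval}. Here $\tau$ and $\tau'$ are two copies of the pair of terms in Lemma \ref{lemma:sim}. The free rows of $\tau$ are filled for $s,\alpha,\beta$, and those of $\tau'$ for $s$ and the first $\rho$ bits of $\alpha'\zz$ and $\beta'\zz$. On a member of $P$, the first step writes the new code on tracks $3$ and $4$. Since $f_s$ is an involution, the second step erases the old code. The last two move the new code to tracks $1$ and $2$. Hence
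$$\psi_0\langle\overline{\rr},u\rangle=\langle\overline{\rr},\alpha u\rangle,\qquad \psi_1\langle\overline{\rr},u\rangle=\langle\overline{\rr'},\alpha'u\rangle\qquad(\overline{\rr}\in P).$$
Apply Lemma \ref{lemma:exchange} with $\beta_0=0\beta$ and $\beta_1=0\beta'$. The sets $Y_0$ and $Y_1$ are the images under $\gamma$ of the left and right sides of the transpositions of this type, so they are disjoint. We obtain a program which performs exactly these transpositions.

{\em Transpositions involving $\rr_*$.} By \eqref{eqn:quiet}, these are $(\rr_*,u,v)\leftrightarrow(\rr_{s_0s},u,v)$. The code $z$ of $\rr_{s_0s}$ consists of padding only, and has length $|s_0s|_S\leq2$ by the choice of $n$. Let $\psi_0$ be the empty routine. Let $\psi_1$ apply $x\mapsto0x$, insert $|s_0s|_S$ blank cells, and write the label of this padding on track $2$ by means of a free row with constant output. Then $\psi_1(u)=\langle z,u\rangle$. Under $\gamma$ the transpositions become
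\begin{align*}
(u,1v)&\longleftrightarrow(\psi_1(u),0v)&&\text{if }\reg(u)\in\CC,\\
(u,v)&\longleftrightarrow(\psi_1(u),0v)&&\text{if }\reg(u)\notin\CC.
\end{align*}
The set $\CC$ is visible and contains the empty register, so it is given by a test as above, and so is its complement. Two more applications of Lemma \ref{lemma:exchange} give programs for these transpositions.

Let $\theta_s^\mu$ be the concatenation of all the programs constructed for $s$. Only finitely many free rows occur in the programs $\theta_s^\mu$. They are distinct, and the contents required of each do not depend on the rest of the table. So for large $m$ they can all be filled at once, and ($*$) holds.

The number $\mu$ entered the programs only through the terms of Lemma \ref{lemma:sim}, which are evaluated by inner instructions. The set of types, the shapes of the tests, the words $\beta_0,\beta_1$ and the numbers of insertions do not depend on it. By Lemma \ref{lemma:exchange}, there is therefore a number $\mu_0$ such that $\theta_s^\mu$ has at most $\mu_0$ outer instructions for all $\mu$ and $s$.

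Now take $\mu=\mu_0$ and $\theta_s=\theta_s^{\mu_0}$. This is a system with bound $\mu_0$, so ($*$) applies to it. Choose its marks, $R$ and $n$ as in Section \ref{sec:mult}, then a sufficiently large $m$, and finally a table as in ($*$), filling the unused rows arbitrarily. Then $\gamma(\xi f_s)=\gamma(\xi)\cdot\theta_s$ for all $\xi$ and $s$.
\end{proof}

By Proposition \ref{prop:action} and Lemma \ref{lemma:regular}, the group $N$ is graph automatic. As $N$ is normal of finite index in $G$, this completes the proof of Theorem \ref{thm:main}.

\end{document}
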